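\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\sS}{\mathsf S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Optimal ambiguity functions of every length]
{CAZAC sequences of every length with optimal ambiguity functions}
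\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $N\ge 6$ we construct $N-5$ sequences of length $N$ with exactly
constant amplitude and exactly zero autocorrelation (CAZAC), all of whose
periodic auto- and cross-ambiguity functions are bounded by $2/\sqrt N$ away
from the main peaks. No CAZAC sequence can do better than $1/\sqrt{N-1}$.
The optimal order was known for special lengths, such as primes, where it
follows from Weil's bound. Our sequences are Galois conjugates of quotients
of double sine values attached to $\QQ(\sqrt{N(N-4)})$. That they are
unimodular rests on a recent theorem of Radchenko and Wheeler on Stark units.
Zero autocorrelation and the ambiguity bound come from a trace formula in
which a negative unit plays the part of Frobenius.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Purpose}

\begin{defn}
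The \emph{cross-ambiguity function} of $u,v:\ZZ/N\ZZ\to\CC$ is
\[
A_N(u,v)[m,n]=\frac1N\sum_{k=0}^{N-1}u[k+m]\overline{v[k]}e^{-2\pi ikn/N},
\]
and $A_N(u)=A_N(u,u)$ is the \emph{ambiguity function} of $u$. We call $u$
\emph{CAZAC} if $|u[k]|=1$ for all $k$ and $A_N(u)[m,0]=0$ for all $m\ne0$.
\end{defn}

A unimodular sequence is CAZAC exactly when its discrete Fourier transform
has constant modulus $\sqrt N$. For such a sequence and $m\neq0$, Parseval's
identity gives $\sum_{n\ne0}|A_N(u)[m,n]|^2=1$, so some sidelobe is at least
$1/\sqrt{N-1}$. Benedetto, Benedetto, and Woodworth \cite{BBW} showed that
this order is attained when $N=p$ is an odd prime: the sidelobes of
Bj\"orck's sequence are less than $2/\sqrt p+4/p$.

We remove the restriction on the length. For every $N\ge6$ we construct CAZAC
sequences $u_1,\dots,u_{N-5}$ such that
\begin{equation}\label{eq:main}
|A_N(u_j,u_l)[m,n]|\le\frac2{\sqrt N}
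\qquad\text{unless } j=l \text{ and } (m,n)=(0,0);
\end{equation}
see Theorem~\ref{thm:main}. At prime lengths, \eqref{eq:main} also removes
the term $4/p$ and replaces one sequence by a family.

For $N\le4$ the bound $2/\sqrt N$ is trivial. For $N=5$ it cannot be met,
since every CAZAC sequence of length $5$ is a chirp \cite[\S1.2]{BBW} and so
has a sidelobe of modulus $1$. Thus \emph{a CAZAC sequence of length $N$ with
sidelobes at most $2/\sqrt N$ exists if and only if $N\neq5$.}

\begin{rem}
We quote one deep result, Theorem~\ref{thm:stark}. It is the archimedean part
of Stark's conjecture for real quadratic fields, and it comes from two 2026
preprints of Radchenko and Wheeler \cite{RW1,RW2}. For the content of the
second we rely on the accounts in \cite{Var,VLO}. Everything else is proved
below from standard facts.
\end{rem}

\begin{rem}
Our sequences are given by a formula followed by a Galois conjugation, so
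they are harder to compute than Bj\"orck's. We do not claim that the constant
$2$ is best possible, and we do not treat aperiodic ambiguity functions.
\end{rem}

\subsection{Background}

The classical CAZAC sequences of arbitrary length are chirps, whose ambiguity
functions have ridges of height $1$. Tensor products of sequences of coprime
lengths inherit the sidelobes of their shortest factor. The constructions
with small sidelobes use finite fields: Bj\"orck's sequences \cite{Bj}, the
two-valued sequences of length $2^r-1$ in \cite{Gol}, and, without zero
autocorrelation, the sequences and signal sets of \cite{All,GHS,WG}.
Truncated polynomial phase sequences give other lengths \cite{LL}, but they
are not CAZAC. We know of no earlier CAZAC construction whose sidelobes tend
to zero along all lengths. The difficulty is that the CAZAC conditions leave
no room for correcting an approximate solution: for prime length they have
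only finitely many solutions with $u[0]=1$ \cite{Haa}.

The closest earlier work is \cite{RW1}. There Radchenko and Wheeler show that
special values of Faddeev's quantum dilogarithm form a function on
$\ZZ/N\ZZ$ that satisfies the identities of Gauss sums. A Galois conjugate of
this function is almost CAZAC, but both it and its Fourier transform are
small at the origin, where the underlying difference equation is singular.
We remove this defect by taking a quotient of two dilogarithms and replacing
the unit $\eps$ by $-\eps$. This unit interchanges the two singularities, so
neither lies among the fixed points at which we sample.

Quotients of this kind are the Boltzmann weights of Faddeev and Volkov
\cite{FV}. Traces of matrix-valued quantum modular cocycles at real quadratic
points, and their relation to finite sums, are studied in \cite{GRW}. Our
trace formula uses Ruelle's transfer operators \cite{Rue} and the algebra of
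holonomic $q$-difference modules \cite{Sab}. The passage from it to a bound
follows Deligne's form of Rankin's method \cite[\S\S1.3, 1.5]{Del}, applied
to a Fourier transform as in Laumon's proof of the Weil conjectures
\cite{Lau}.

\subsection{Outline}
The sequences are defined in Section~\ref{sec:seq}.
Sections~\ref{ssec:sheaf}--\ref{ssec:weil} establish a substitute for Weil's
bound, and Section~\ref{ssec:main} deduces \eqref{eq:main}.
Section~\ref{sec:table} contains an example and a table.

\section{Double sine sequences and Stark units}\label{sec:seq}

Write $e(z)=e^{2\pi iz}$. Fix $N\ge6$, and define $\eps>1$ by
$\eps+\eps^{-1}=N-2$. Put
\[
K=\QQ(\eps),\qquad \Lambda=\ZZ+\ZZ\eps,\qquad
\delta=\eps-\eps^{-1},\qquad q=e(\eps).
\]
Then $q$ is not a root of unity, and
\begin{equation}\label{eq:rings}
\Lambda/(1+\eps)\cong\ZZ/N\ZZ,\qquad
\Lambda/(\eps-1)\cong\ZZ/(N-4)\ZZ,\qquad (1+\eps)^2=N\eps .
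\end{equation}
Let $\xi'$ be the conjugate of $\xi\in K$, and let
$\ell(\xi)=(\xi-\xi')/\delta$ be the coefficient of $\eps$ in $\xi$ with
respect to the basis $1,\eps$. Congruences between complex numbers are modulo
$\Lambda$, and \emph{coset} means coset of $\Lambda$. We fix, once and for
all, an automorphism $\sigma$ of the field $\CC$ with
$\sigma\eps=\eps^{-1}$.

The \emph{double sine function} $\sS$ with periods $1,\eps$ is meromorphic,
has its zeros and poles in $\Lambda$, and satisfies $\sS(1)=\sqrt\eps$ and
\begin{equation}\label{eq:S}
\sS(z+\eps)=\frac{\sS(z)}{2\sin\pi z},\qquad
\sS(z+1)=\frac{\sS(z)}{2\sin(\pi z/\eps)} .
\end{equation}
\emph{Faddeev's quantum dilogarithm} $\phi$ is defined by
\[
\phi(z-1)=\sS(z)\exp\Big(-\frac{\pi i}{2\eps}
\Big(z^2-(1+\eps)z+\frac{1+3\eps+\eps^2}6\Big)\Big).
\]
Hence $\phi(0)=\zeta\sqrt\eps$ with $\zeta=e((5-N)/24)$, and
\begin{equation}\label{eq:phi}
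\phi(z)=(1-e(z))\phi(z+\eps),\qquad \phi(z-1)=(1-e(z/\eps))\phi(z).
\end{equation}
In each vertical strip, $\sS^{\pm1}$ and $\phi^{\pm1}$ grow at most
exponentially as $|\im z|\to\infty$. See \cite{KK} and \cite[\S2]{RW1} for
these facts. As usual, $(Z;q)_m$ is defined for $m\in\ZZ$ by $(Z;q)_0=1$ and
$(Z;q)_{m+1}=(1-q^mZ)(Z;q)_m$.

\begin{thm}[Radchenko and Wheeler]\label{thm:stark}
Let $x\in K\smallsetminus\Lambda$ and $r\ge1$ satisfy $\eps^{-r}x\equiv x$,
and put $m=\ell(\eps^{-r}x-x)$. Then
\[
E_r(x)=\frac1{(e(x);q)_m}\prod_{i=0}^{r-1}\phi(\eps^{-i}x)
\]
is algebraic, and $|\sigma E_r(x)|=1$.
\end{thm}

Up to a root of unity, $E_r(x)$ is the value $F_{\gamma^r}(u)$ of \cite{RW1}
for $\gamma=\left(\begin{smallmatrix}N-2&-1\\1&0\end{smallmatrix}\right)$.
Algebraicity is \cite[Theorem~1]{RW1}. The second assertion comes from the
reciprocity law for Stark--Shintani invariants proved in \cite{RW2}: complex
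conjugation above the second real place of $K$ acts through a sign class,
and that class inverts the invariants \cite[\S2.3]{RW1}. The passage from
Stark's formulation to the one above, for arbitrary orders of $K$, is in
\cite{Kop,AFK}.

\begin{defn}\label{def:seq}
For $1\le j\le N-5$ and $k\in\ZZ$, put
\[
a_j=\frac j\delta,\qquad b_j=-\eps a_j,\qquad x_k=\frac{k\eps}{1+\eps},\qquad
v_j[k]=e\Big(\frac{jk}{2N}\Big)\frac{\sS(x_k-a_j)}{\sS(x_k-b_j)} .
\]
The \emph{double sine sequences} of length $N$ are
$u_j[k]=\sigma\big(v_j[k]/v_j[0]\big)$.
\end{defn}

The next lemma shows that $v_j[k]$ is finite and nonzero. Periodicity will be
established in Section~\ref{ssec:main}.

\begin{lem}\label{lem:pos}
The map $k\mapsto x_k$ identifies $\ZZ/N\ZZ$ with
$(1+\eps)^{-1}\Lambda/\Lambda$. We have $a_j\not\equiv b_j$, and neither
number is congruent to any $x_k$. If $a_j-x_m\equiv a_l$ or
$b_j-x_m\equiv b_l$, then $j=l$ and $N\mid m$.
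\end{lem}

\begin{proof}
The first assertion follows from \eqref{eq:rings}. Next,
$(1+\eps)a_j=a_j-b_j=j\eps/(\eps-1)$ and
$(1+\eps)b_j=-\eps(a_j-b_j)$. By \eqref{eq:rings}, $j\eps/(\eps-1)$ lies in
$\Lambda$ only if $(N-4)\mid j$. This gives the second assertion. For the
third, multiply the congruence by $1+\eps$ to get $j=l$; then $x_m\equiv0$.
\end{proof}

\section{The main theorem}

\subsection{Sheaves and their trace functions}\label{ssec:sheaf}

Let $\vt=\pm\eps^h$ with $h\ge1$. For $r\ge1$ put
\[
X_r=(\vt^r-1)^{-1}\Lambda/\Lambda,\qquad \nu_r=(1-\vt^r)(1-\vt^{-r}).
\]
The group $X_r$ has order $|\nu_r|$, and every element of $K/\Lambda$ lies in
some $X_r$.

Let $\cR$ be the ring of meromorphic functions on $\CC$ whose poles lie in
$K$ and which, in each vertical strip, are $O(e^{C|\im z|})$ for
$|\im z|\ge1$, with $C$ depending on the strip. Such a function has finitely
many poles in each strip. If it has period $1$, it is a rational function of
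$Z=e(z)$. Let $\cO_s$ be the ring of holomorphic germs at $s$.

\begin{defn}\label{def:sheaf}
A \emph{sheaf} of rank $n$ over $\vt$ consists of the following.
\begin{enumerate}
\item[a.] Operators on $\cR^n$,
\[
\tau_\lambda f(z)=c_\lambda(z)f(z+\lambda)\quad(\lambda\in\Lambda),\qquad
Ff(z)=\Phi(z)f(z/\vt),
\]
with $c_\lambda,\Phi\in GL_n(\cR)$, $c_1=I$,
$\tau_\lambda\tau_\mu=\tau_{\lambda+\mu}$, and
$F\tau_\lambda=\tau_{\vt\lambda}F$.
\item[b.] For each $s\in\CC$, a \emph{stalk} $M_s\supseteq\cO_s^n$, which is a
free $\cO_s$-module of rank $n$ of meromorphic germs. We require
$\tau_\lambda M_{s+\lambda}=M_s$ and $FM_{s/\vt}=M_s$, and that
$M_s=\cO_s^n$ outside finitely many cosets contained in $K$.
\end{enumerate}
We write $\cM$ for the sheaf, and also for the space of $f\in\cR^n$ whose
germs all lie in the stalks.
\end{defn}

Put $T=\tau_\eps$ and $\Omega=c_\eps$. The matrix $\Omega$ is rational in $Z$
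and determines every $c_\lambda$. The space $M$ of $1$-periodic elements of
$\cM$ is a module over
\[
\cD=\CC\langle Z^{\pm1},T^{\pm1}\rangle,\qquad TZ=qZT .
\]

If $x\in K$ represents a point of $X_r$, then $x/\vt^r+\lambda=x$ for a
unique $\lambda\in\Lambda$. The operator $F^r\tau_\lambda$ acts on the fibre
$M_x/(z-x)M_x$. We call this action the \emph{local Frobenius} and denote its
trace by $t_r(x)$. Up to conjugacy it depends only on $x$ modulo $\Lambda$,
and its $k$th power is the local Frobenius of $x$ as a point of $X_{rk}$.

There are four evident operations on sheaves. Tensor products multiply trace
functions. Replacing $F$ by $F^r$ gives a sheaf over $\vt^r$. The operator
$F$ may be multiplied by a nonzero constant. Finally, for $a\in X_1$ we may
substitute $z+a$ for $z$, taking the operator $F\tau_\lambda$ that fixes $a$
as the new $F$; the trace functions become $t_r(x+a)$.

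\begin{lem}\label{lem:min}
Given operators as in Definition~\ref{def:sheaf}\textup{(a)} with $n=1$,
suppose that no coset contains both a zero and a pole of $\Omega$. Then
$M_s=\sum_{j\in\ZZ}\cO_s\,T^j1$ defines a sheaf, which we call
\emph{minimal}. Moreover, $\Omega$ and $\vt$ determine $F$ up to a constant.
\end{lem}

\begin{proof}
We have $T^{j+1}1=\Omega(z+j\eps)\,T^j1$. So the order of $T^j1$ at $s$ is
monotone in $j$ and eventually constant in both directions. Hence $M_s$ is
generated by $T^j1$ and $T^{-j}1$ for any large $j$, and only the invariance
under $F$ needs proof.

Let $(M'_s)$ be any $\Lambda$-invariant family of stalks that contains
$\cO_s$ at all but finitely many points with $0\le\re s<1$. For large $|j|$
we have $1\in M'_{s+j\eps}$, so $T^j1\in M'_s$. Thus $M'_s\supseteq M_s$.
This applies to the images of $(M_s)$ under both $F$ and $F^{-1}$, so these
images equal $(M_s)$.

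The quotient of two choices of $\Phi$ is meromorphic with periods $1$ and
$\eps$, and is therefore constant.
\end{proof}

Let $\cE^{\pm}$ be the minimal sheaf over $\eps$ with
$\Omega=(1-Z)^{\pm1}$ and $\Phi=\phi^{\pm1}$. The relation
$F\tau_\lambda=\tau_{\eps\lambda}F$ for the basis $\lambda=1,\eps^{-1}$ of
$\Lambda$ is \eqref{eq:phi}. At $x\not\equiv0$ the trace function is
$E^\pm_r(x)=E_r(x)^{\pm1}$. The stalks at $0$ are $\cO_0$ and $z^{-1}\cO_0$
respectively, on whose fibres $F$ acts by $\phi(0)$ and $\eps/\phi(0)$. Thus
$E_r^\pm(0)=\zeta^{\pm r}\eps^{r/2}$. With Theorem~\ref{thm:stark}, this
gives, for even $r$,
\begin{equation}\label{eq:Econj}
\sigma E^-_r(x)=\overline{\sigma E^+_r(x)},\qquad
|\sigma E^\pm_r(x)|=\begin{cases}1&\text{if }x\not\equiv0,\\
\eps^{-r/2}&\text{if }x\equiv0.\end{cases}
\end{equation}

\subsection{A trace formula}

Let $H^i=H^i(\Lambda,\cM)$ be the group cohomology. The operator $F$ acts on
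it; on $1$-cocycles, $(F\gamma)(\lambda)=F(\gamma(\lambda/\vt))$. The
following lemma does not involve $F$.

\begin{lem}\label{lem:coh}
We have $H^0=\ker(T-1\mid M)$, $H^1=M/(T-1)M$, and $H^2=0$. These spaces are
finite dimensional.
\end{lem}

\begin{proof}
We first show that $\tau_1-1$ maps $\cM$ onto itself. Let $f\in\cM$, choose a
real number $c\notin K$, and put $p(z)=\cos^k2\pi(z-c)$, with $k$ so large
that $f/p$ decays exponentially near the line $\re z=c$. For
$c<\re z<c+1$ define
\begin{equation}\label{eq:cauchy}
g(z)=\int_{c+i\RR}\frac{p(z)}{p(y)}\,\frac{f(y)\,dy}{e(y-z)-1}.
\end{equation}
Moving the contour slightly continues $g$ to a wider strip, where it has
exponential growth. The residue at $y=z$ gives $g(z+1)-g(z)=f(z)$. This
equation continues $g$ to an element of $\cM$.

Hence the cohomology of $\ZZ\subset\Lambda$ is $M$, in degree $0$, and the
three formulas follow. The element $m\in M$ corresponds to the cocycle with
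$\gamma(1)=0$ and $\gamma(\eps)=m$.

Invariant vectors that are independent over $\CC$ are independent over
$\CC(Z)$, so $\dim H^0\le n$. The $\cD$-module $M$ is generated by the
standard basis together with generators of one stalk in each exceptional
coset. Each generator is annihilated by some nonzero
$L=\sum_ip_i(T)Z^i\in\cD$, because $M\subset\CC(Z)^n$. It remains to see that
$\cD/(\cD L+(T-1)\cD)$ is finite dimensional. This space is spanned by the
$Z^j$, subject to $\sum_ip_i(q^{-j})Z^{i+j}=0$. For large $|j|$ the two
extreme coefficients are nonzero, so finitely many $Z^j$ suffice.
\end{proof}

\begin{thm}\label{thm:trace}
For every sheaf and every $r\ge1$,
\[
\sum_{x\in X_r}t_r(x)=\sgn(\nu_r)\,(1-\vt^{-r})
\big(\tr(F^r\mid H^0)-\tr(F^r\mid H^1)\big).
\]
\end{thm}

\begin{proof}
Replacing $F$ by $F^r$, we may assume $r=1$.

\emph{Step 1: cochains.} Let $C_\bullet$ be the Koszul resolution of $\ZZ$
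over $\ZZ[\Lambda]$, with ranks $d_0,d_1,d_2=1,2,1$. Choose a chain map
$\psi:C_\bullet\to C_\bullet$ that lifts the identity of $\ZZ$ and is
semilinear with respect to $\lambda\mapsto\lambda/\vt$. On
$\operatorname{Hom}_\Lambda(C_i,\cM)=\cM^{d_i}$ put
$\Psi_i\gamma=F\circ\gamma\circ\psi$. The $\Psi_i$ commute with the
differentials and induce $F$ on cohomology. Their matrix entries are finite
integer combinations of operators $F\tau_\lambda$. Write the alternating sum
of their diagonal entries as $\sum_\lambda m(\lambda)F\tau_\lambda$.

If $\chi$ is a character of $\Lambda/(1-\vt^{-1})\Lambda$, then
$\sum m(\lambda)\chi(\lambda)$ is the Lefschetz number of $\psi$ on
$H^\bullet(\Lambda,\chi)$. This is $0$ for $\chi\ne1$, since the cohomology
vanishes, and it is $\det(1-\vt^{-1}\mid\Lambda)=\nu_1$ for $\chi=1$. Hence
\begin{equation}\label{eq:index}
\text{the sum of $m(\lambda)$ over each class modulo $(1-\vt^{-1})\Lambda$
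is $\sgn\nu_1$.}
\end{equation}
These classes correspond to the points of $X_1$, through the fixed points of
the maps $g_\lambda(z)=z/\vt+\lambda$.

\emph{Step 2: traces.} Consider only the finitely many $\lambda$ that occur
in the $\Psi_i$. Choose $R\notin K$ so large that each $g_\lambda$ maps the
closed disc $|z|\le R$ into its interior. Let $\Sigma\subset K$ be a finite
$\vt$-stable union of cosets that includes $X_1$ and the exceptional cosets.
The set $\Sigma_B=\{s\in\Sigma:|s'|\le B\}$ is discrete. Take the holomorphic
vector bundle with stalks $M_s$ on $\Sigma_B$ and $\cO_s^n$ elsewhere,
trivialize it near the closed disc, and let $\cH_B$ be its Hardy space of
sections. Every element of $\cM$ restricts to an element of $\cH_B$ for large
$B$.

Since $g_\lambda(s)'=\vt s'+\lambda'$, we can choose $B_0$ such that
$|s'|>B_0$ implies $|g_\lambda(s)'|\ge|s'|+1$. We also require $\Sigma_{B_0}$
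to contain the fixed points of the $g_\lambda$, and the poles in the disc of
the multipliers of the $F\tau_\lambda$. Checking stalk by stalk, we get
\begin{equation}\label{eq:drop}
F\tau_\lambda\,\cH_{B+1}\subseteq\cH_B\qquad(B\ge B_0).
\end{equation}
In the trivialization, $F\tau_\lambda$ acts on $\cH_B$ as
$f\mapsto C\cdot(f\circ g_\lambda)$, with $C$ holomorphic near the closed
disc. Such an operator is of trace class, with trace
$\tr C(x)/(1-\vt^{-1})$, where $x$ is the fixed point of $g_\lambda$
\cite{Rue}. Here $\tr C(x)=t_1(x)$. By \eqref{eq:index},
\begin{equation}\label{eq:AB}
\sum_i(-1)^i\tr(\Psi_i\mid\cH_B^{d_i})
=\frac{\sgn\nu_1}{1-\vt^{-1}}\sum_{x\in X_1}t_1(x).
\end{equation}

\emph{Step 3: eigenspaces.} Let $\alpha\ne0$. Suppose that
$f\in\cH_B^{d_i}$ and that $(\alpha-\Psi_i)f$ is the restriction of some
$f_0\in\c M^{d_i}$. Then $f$ is also such a restriction. Indeed, the equation
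$f=\alpha^{-1}(f_0+\Psi_if)$ continues $f$ to larger and larger discs, with
germs in the stalks. Each $g_\lambda$ preserves the strip $|\re z|\le a$ for
$a\ge R$, and it divides $|\im z|$ by $|\vt|$. So the supremum $\mu(Y)$ of
$|f|$ on the part $1\le|\im z|\le Y$ of that strip satisfies
$\mu(Y)\le Ce^{CY}(1+\mu(Y/|\vt|))$ for $Y\ge|\vt|$. Iteration gives
$\mu(Y)=e^{O(Y)}$.

Let $V^i_\alpha$ be the generalized $\alpha$-eigenspace of $\Psi_i$ on
$\cH_B^{d_i}$. It is finite dimensional, and by \eqref{eq:drop} it does not
depend on $B\ge B_0$. By the preceding paragraph it lies in $\cM^{d_i}$, and
the Riesz decompositions of the spaces $\cH_B^{d_i}$ yield
\[
\cM^{d_i}=V^i_\alpha\oplus(\alpha-\Psi_i)^k\cM^{d_i}
\qquad\text{for all large }k,
\]
with $\alpha-\Psi_i$ bijective on the second summand. This is a decomposition
of complexes. Hence $\sum(-1)^i\dim V^i_\alpha$ is the multiplicity of
$\alpha$ on $H^0$ minus its multiplicity on $H^1$. By Lidskii's theorem, the
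left side of \eqref{eq:AB} is therefore $\tr(F\mid H^0)-\tr(F\mid H^1)$.
\end{proof}

\subsection{The Fourier transform}

\begin{defn}
A minimal sheaf $\cL$ is \emph{balanced of degree} $d\ge1$ if
\begin{equation}\label{eq:bal}
\Omega(z)=e(w_0)\prod_{i=1}^d\frac{1-e(z-\alpha_i)}{1-e(z-\beta_i)},
\qquad w_0,\alpha_i,\beta_i\in K,
\end{equation}
with $\alpha_i\not\equiv\beta_k$ for all $i,k$. A point is \emph{regular} if
it is congruent to no $\alpha_i$ or $\beta_i$.
\end{defn}

We now adjoin a second variable $w$. For a rank one sheaf $\cL$, put
$\kappa=(\vt^{-2}-1)/\delta$ and
\begin{equation}\label{eq:two}
\begin{aligned}
\tau_\lambda f(z,w)&=e(\ell(\lambda)w)\,c_\lambda(z)f(z+\lambda,w),\\
\hat\tau_\mu f(z,w)&=e(\ell(\mu)z)\,f(z,w+\mu),\\
Ff(z,w)&=e(\kappa zw)\,\Phi(z)f(z/\vt,w/\vt).
\end{aligned}
\end{equation}
The identities $\ell(\mu)\lambda-\ell(\lambda)\mu\in\ZZ$ and
$\kappa\vt\lambda=\ell(\lambda)/\vt-\ell(\vt\lambda)$ show that
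$\tau_\lambda$ and $\hat\tau_\mu$ commute, that
$F\tau_\lambda=\tau_{\vt\lambda}F$, and that
$F\hat\tau_\mu=\hat\tau_{\vt\mu}F$. The operator $F^r$ has the same form,
with $\vt^r$ in place of $\vt$.

For fixed $w$, the $\tau_\lambda$ make $\cL$ into a $\Lambda$-module $\cL_w$,
in which $T$ is replaced by $e(w)T$. If $w\in X_r$ and
$\mu=(1-\vt^{-r})w$, then $F^r\hat\tau_\mu$ makes $\cL_w$ a sheaf over
$\vt^r$. Its trace function is $t_r(x)\langle x,w\rangle_r$, where, with
$\lambda=(1-\vt^{-r})x$,
\[
\langle x,w\rangle_r
=e\Big(\frac{\vt^{-2r}-1}{\delta}\,xw+\ell(\lambda)\vt^{-r}w+\ell(\mu)x\Big)
=e(\ell(x'\mu)).
\]
The form $\ell(\lambda'\mu)$ is unimodular on $\Lambda$. Hence
$\langle\cdot,w\rangle_r$ runs through all characters of $X_r$ as $w$ runs
through $X_r$.

\begin{lem}\label{lem:FT}
Let $\cL$ be balanced of degree $d$. There is a sheaf $\cF$ of rank $d$ whose
trace functions $\hat t_r$ satisfy
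\begin{equation}\label{eq:FT}
\sum_{x\in X_r}t_r(x)\langle x,w\rangle_r
=-\sgn(\nu_r)(1-\vt^{-r})\,\hat t_r(w)\qquad(w\in X_r),
\end{equation}
and whose $q$-difference module over $\CC(W)$, $W=e(w)$, is irreducible. The
same holds with $\langle x,w\rangle_r^{-1}$ in place of
$\langle x,w\rangle_r$.
\end{lem}

\begin{proof}
\emph{Step 1: the module $M$.} Write $\Omega=P(Z)/Q(Z)$, where $P$ and $Q$
have degree $d$ and nonzero constant terms. Then $M=\cD\cdot1$ is a quotient
of $M^\sharp=\cD/\cD(QT-P)$. Over $\CC[Z^{\pm1}]$, the module $M^\sharp$ has
generators $T^j$ and relations $Q(q^jZ)T^{j+1}=P(q^jZ)T^j$. At any given
point, either all the $P(q^jZ)$ or all the $Q(q^jZ)$ are units, and only
finitely many of the others are not. So every localization of $M^\sharp$ is
free of rank one, and $M^\sharp=M$.

The module $M$ is simple. Indeed, every coset contains infinitely many
points, distinct modulo $\ZZ$, at which $M_s=\cO_s$. A nonzero $f\in M$
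generates the stalk at one of them. Hence $\cD f$ generates all stalks, and
$\cD f=M$.

Now let $W=T^{-1}$ act on $M$. Multiplying $(QT-P)1=0$ by $Z^j$ gives
\[
\sum_{i=0}^d(Q_iq^{-i-j}T-P_i)Z^{i+j}=0\qquad(j\in\ZZ).
\]
Since $M=M^\sharp$, the elements $1,Z,\dots,Z^{d-1}$ form a basis of
$\CC(W)\otimes M$. By simplicity, $M$ has no $\CC[W^{\pm1}]$-torsion, so it
embeds in $\CC(W)^d$. Solving the recursion upward or downward, we divide by
each of a sequence of distinct linear factors once. Thus the coordinates of
every $Z^j$ have at most simple poles, and these lie in
$T\in q^\ZZ P_0/Q_0\cup q^\ZZ P_d/Q_d$. The corresponding $w$ form at most
two cosets, both in $K$.

We take $\cO_w\cdot M$ as the stalk of $\cF$ at $w$. It is free of rank $d$,
and its fibre is
\[
V_w=M/(e(w)T-1)M=H^1(\Lambda,\cL_w).
\]
The operator $\hat\tau_\eps$ is multiplication by $Z$, which is semilinear
over $\CC(W)$ because $ZW=qWZ$. A nonzero $Z$-stable subspace of $\CC(W)^d$
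meets $M$ in a nonzero $\cD$-submodule, and so contains $M$. This proves
irreducibility.

\emph{Step 2: Frobenius.} The operator $F$ of \eqref{eq:two} induces
isomorphisms $V_{w/\vt}\to V_w$, compatible with the $\hat\tau_\mu$. We must
control their dependence on $w$.

Fix $m\in M$, and confine $w$ to a vertical strip. Apply $F$ to the cocycle
of $\cL_{w/\vt}$ that corresponds to $m$, and call the result $\gamma_w$.
Both $\gamma_w(1)$ and $\gamma_w(\eps)$ are finite sums
$\sum_je(\kappa zw+jw/\vt)f_j(z)$, with $f_j\in\cL$ independent of $w$. On a
product of two strips,
$|e(\kappa zw)|\le e^{C(|\im z|+|\im w|)}$. So we can solve
$(\tau_1-1)g_w=\gamma_w(1)$ by \eqref{eq:cauchy}, with $c$ and $k$
independent of $w$. The image of $m$ in $V_w$ is represented by
\[
\gamma_w(\eps)-(e(w)T-1)g_w\in M .
\]
The poles of this function, their orders, and its rate of growth in $z$ are
bounded independently of $w$. It therefore lies in a fixed finite dimensional
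subspace of $M$. Its coordinates there can be recovered from its values at
finitely many nonreal points $z$. Hence it equals $\sum_ih_i(w)m_i$, with
fixed $m_i\in M$ and with $h_i$ holomorphic and of exponential growth in the
strip.

Taking $m=1,\dots,Z^{d-1}$ gives a matrix $\hat\Phi(w)$ with entries in
$\cR$. For arbitrary $m$, the operator $f\mapsto\hat\Phi(w)f(w/\vt)$ sends
$m$ to $\sum h_i(w)m_i$, since this holds for generic $w$. So it maps stalks
into stalks, and it induces the given map $V_{w/\vt}\to V_w$ for every $w$.
The same argument applies to $F^{-1}$. Thus $\cF$ is a sheaf.

For $w\in X_r$, the local Frobenius of $\cF$ is the action of
$F^r\hat\tau_\mu$ on $H^1(\Lambda,\cL_w)$. Also $H^0(\Lambda,\cL_w)=0$, as
$M$ has no torsion. Theorem~\ref{thm:trace} now gives \eqref{eq:FT}. For the
last assertion, invert the three exponential factors in \eqref{eq:two}.
\end{proof}

\subsection{A substitute for Weil's bound}\label{ssec:weil}

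\begin{lem}\label{lem:mono}
Let $\cF,\cF'$ be sheaves whose $q$-difference modules are irreducible. There
is $\rho>0$ such that, for all $k\ge1$, every eigenvalue $\omega$ of $F$ on
$H^0(\Lambda,(\cF\otimes\cF')^{\otimes k})$ satisfies
$|\sigma\omega|=\rho^k$.
\end{lem}

\begin{proof}
Choose $r$ and $w\in X_r$ outside the exceptional cosets. Let $V,V'$ be the
fibres at $w$, and let $\varphi\in GL(V)\times GL(V')$ be the local
Frobenius. The rational functions regular on $q^\ZZ e(w)$ form a principal
ideal domain with no nonzero proper shift-stable ideal. Finitely generated
$q$-difference modules over this ring are therefore free. They form a
Tannakian category in which evaluation at $w$ is a fibre functor.

Let $G\subset GL(V)\times GL(V')$ be the group of the subcategory generated
by our two modules \cite[II, Theorem~2.11]{DMOS}. It acts irreducibly on $V$
and on $V'$, so it is reductive. Its invariants in any tensor construction
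are the values at $w$ of the $\Lambda$-invariant vectors. On these values,
$F^r$ acts through $\varphi$. A reductive group is the subgroup fixing all
its invariant tensors \cite[I, Proposition~3.1]{DMOS}. Hence $\varphi$
normalizes $G$.

Let $\mathfrak n$ be the Lie algebra of the normalizer of $G$ in
$GL(V)\times GL(V')$. Then $G$ acts trivially on $\mathfrak n/\mathfrak g$.
Complete reducibility and Schur's lemma give
$\mathfrak n=\mathfrak g+\CC^2$, where $\CC^2$ denotes the pairs of scalars.
So some power $\varphi^i$, $i\ge1$, lies in $G\cdot(c,c')$ with
$c,c'\in\CC^\times$. Then $F^{ri}$ acts on the $k$th invariant space as
$(cc')^k$, and $\rho=|\sigma(cc')|^{1/(ri)}$ is as required.
\end{proof}

\begin{thm}\label{thm:weil}
Let $\cL$ be balanced of degree $d$ over $\vt$, and suppose that
$|\sigma t_1(x)|=1$ at one regular point $x\in X_1$. Then the same holds at
every regular point of $X_1$, and
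\[
\Big|\sum_{x\in X_1}\sigma t_1(x)\,\chi(x)\Big|\le d\sqrt{|X_1|}
\]
for every character $\chi$ of $X_1$.
\end{thm}

\begin{proof}
Choose an even $h$ such that $X_h$ contains the numbers
$w_0,\alpha_i,\beta_i$ of \eqref{eq:bal}. Put $\theta=\vt^h$, which is an
even power of $\eps$. Until the last step we replace $F$ by $F^h$, so that
$X_r$ and $t_r$ refer to $\theta$.

\emph{Step 1: absolute values.} Form the tensor product of the translates of
$\cE^+$ by the $\alpha_i$, the translates of $\cE^-$ by the $\beta_i$, and
the twist by $w_0$ of the trivial sheaf. It has the same $\Omega$ as $\cL$,
and it is minimal because no zeros and poles cancel. By Lemma~\ref{lem:min}
it is $\cL$, up to a constant $C$ in $F$. Thus
\[
t_r(x)=C^r\langle x,w_0\rangle_r\prod_{i=1}^d
E^+_{\theta^r}(x-\alpha_i)\,E^-_{\theta^r}(x-\beta_i),
\]
where $E^\pm_{\eps^j}$ stands for $E^\pm_j$. By \eqref{eq:Econj} and the
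hypothesis, $|\sigma C|=1$. So $|\sigma t_r|=1$ at regular points, and
$|\sigma t_r|\le1$ at the at most $2d$ others. This proves the first
assertion.

Let $\cL'$ be the minimal sheaf with $\Omega^{-1}$ and $\Phi^{-1}$. It is
balanced, and by \eqref{eq:Econj} its trace functions satisfy
$\sigma t'_r=\overline{\sigma t_r}$ at all points.

\emph{Step 2: positivity.} Let $\cF$ be the transform of $\cL$ given by
Lemma~\ref{lem:FT}, and let $\cF'$ be the transform of $\cL'$ with the
inverse kernel. By \eqref{eq:FT}, applying $\sigma$ to the trace function of
$\cF\otimes\cF'$ gives
\[
g_r(w)=|\sigma\hat t_r(w)|^2
=\frac1{(\theta^r-1)^2}
\Big|\sum_{x\in X_r}\sigma t_r(x)\,\sigma\langle x,w\rangle_r\Big|^2 .
\]
Apply Theorem~\ref{thm:trace} to $(\cF\otimes\cF')^{\otimes k}$, and then
apply $\sigma$. Since $\nu_r<0$ and $\sigma\theta=\theta^{-1}$, we obtain
\begin{equation}\label{eq:moment}
\frac1{\theta^r-1}\sum_{w\in X_r}g_r(w)^k
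=\sum_i\omega_{k,i}^r-\sum_j\eta_{k,j}^r .
\end{equation}
Here the $\omega_{k,i}$ and $\eta_{k,j}$ are the images under $\sigma$ of the
eigenvalues on $H^0$ and $H^1$. Note that $\sigma$ has reversed the sign, so
that the unknown eigenvalues on $H^1$ now enter negatively.

By Lemma~\ref{lem:mono}, $|\omega_{k,i}|=\rho^k$. To find $\rho$, take $k=1$.
We have $|X_r|=(\theta^r-1)^2/\theta^r$ and
$\sum_x|\sigma t_r(x)|^2=\theta^r+O(1)$. By Parseval's identity, the left
side of \eqref{eq:moment} is $\theta^{-r}+O(\theta^{-2r})$. Hence
$\theta^{-1}$ is one of the $\omega_{1,i}$, and $\rho=\theta^{-1}$.

\emph{Step 3: Rankin's argument.} By \eqref{eq:moment},
\[
\exp\Big(\sum_{r\ge1}\frac{U^r}{r(\theta^r-1)}\sum_{w\in X_r}g_r(w)^k\Big)
=\frac{\prod_j(1-\eta_{k,j}U)}{\prod_i(1-\omega_{k,i}U)} .
\]
The right side is holomorphic for $|U|<\theta^k$. The series in the exponent
has nonnegative coefficients, which are at most those of its exponential. So
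it too converges for $|U|<\theta^k$. Retaining a single point $w\in X_1$, we
get
\[
\limsup_{r\to\infty}g_r(w)^{1/r}\le\theta^{-1+1/k}.
\]
The left side is the maximum of $|\sigma\xi|^2$ over the eigenvalues $\xi$ of
the local Frobenius of $\cF$ at $w$. Letting $k\to\infty$ gives
$|\sigma\xi|\le\theta^{-1/2}$.

\emph{Step 4: return to $\vt$.} Taking $h$th roots, each of the $d$
eigenvalues of the original local Frobenius at $w\in X_1$ satisfies
$|\sigma\xi|\le|\vt|^{-1/2}$. Every character of $X_1$ has the form
$\sigma\langle\cdot,w\rangle_1$. By \eqref{eq:FT}, the sum in the theorem has
modulus at most $|1-\vt|\,d\,|\vt|^{-1/2}=d\sqrt{|\nu_1|}$.
\end{proof}

\subsection{Main bound}\label{ssec:main}

From now on $\vt=-\eps$. Then $X_1=(1+\eps)^{-1}\Lambda/\Lambda$ consists of
the $N$ points $x_k$.

\begin{lem}\label{lem:B}
For $1\le j\le N-5$ there is a balanced sheaf $\cL_j$ of degree $1$ over
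$-\eps$, with $\alpha_1=a_j$ and $\beta_1=b_j$, such that $t_1(x_k)=v_j[k]$.
\end{lem}

\begin{proof}
Write $a=a_j$, $b=b_j$, and $\kappa_0=j/(2(1+\eps))$. Put
\[
\Omega(z)=e(-\kappa_0\eps)\frac{\sin\pi(z-a)}{\sin\pi(z-b)},\qquad
\Phi(z)=e(\kappa_0z)\frac{\sS(z-a)}{\sS(z-b)} .
\]
By Lemma~\ref{lem:pos}, $\Omega$ has the form \eqref{eq:bal}. For the basis
$\lambda=1$, $1/\vt=\eps-(N-2)$ of $\Lambda$, the relation
$F\tau_\lambda=\tau_{\vt\lambda}F$ reads
\[
\Omega(z)\Phi(z+\eps)=\Phi(z),\qquad \Phi(z+1)=\Phi(z)\,\Omega(-z/\eps).
\]
The first equation is immediate from \eqref{eq:S}. For the second, note that
$(z-b)/\eps=z/\eps+a$ and $(z-a)/\eps=z/\eps+b+j$. So \eqref{eq:S} gives
\[
\frac{\Phi(z+1)}{\Phi(z)}
=(-1)^je(\kappa_0)\frac{\sin\pi(z/\eps+a)}{\sin\pi(z/\eps+b)}
=\Omega(-z/\eps),
\]
because $e(\kappa_0(1+\eps))=(-1)^j$. Let $\cL_j$ be the minimal sheaf.

Finally, $x_k/\vt+k=x_k$, the multiplier of $\tau_k$ is $1$, and $x_k$ is
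regular by Lemma~\ref{lem:pos}. Hence $t_1(x_k)=\Phi(x_k)$. This is $v_j[k]$,
since $\kappa_0x_k=jk/(2N)$ by \eqref{eq:rings}.
\end{proof}

\begin{thm}\label{thm:main}
Let $N\ge6$. The double sine sequences $u_1,\dots,u_{N-5}$ have period $N$
and are CAZAC. They satisfy
\[
|A_N(u_j,u_l)[m,n]|\le\frac2{\sqrt N}
\]
for all $j,l$ and all $m,n\in\ZZ/N\ZZ$, except when $j=l$ and $m=n=0$.
\end{thm}

\begin{proof}
Divide the operator $F$ of $\cL_j$ by $v_j[0]$. Then
$\sigma t_1(x_k)=u_j[k]$, so $u_j$ has period $N$, and $u_j[0]=1$. All points
of $X_1$ are regular, by Lemma~\ref{lem:pos}. Theorem~\ref{thm:weil} with
$d=1$ shows that $|u_j[k]|=1$ for all $k$, and that each of the $N$ Fourier
coefficients of $u_j$ has modulus at most $\sqrt N$. By Parseval's identity,
each has modulus exactly $\sqrt N$. So $u_j$ is CAZAC.

If $j=l$ and $m=0$, then $A_N(u_j)[0,n]=0$ for $n\ne0$, since $|u_j|=1$.
Otherwise, translate $\cL_j$ by $x_m$, and divide its multipliers by those of
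$\cL_l$. The resulting $\Omega$ has
\[
\text{zeros at }a_j-x_m,\ b_l\qquad\text{and}\qquad
\text{poles at }b_j-x_m,\ a_l .
\]
By Lemma~\ref{lem:pos}, no zero is congruent to a pole, and none of these
four points lies in $X_1$. The associated minimal sheaf is therefore balanced
of degree $2$, and its trace function satisfies
\[
\sigma t_1(x_k)=u_j[k+m]/u_l[k]=u_j[k+m]\,\overline{u_l[k]} .
\]
Theorem~\ref{thm:weil}, with $\chi(x_k)=e(-kn/N)$, gives
$N\,|A_N(u_j,u_l)[m,n]|\le2\sqrt N$.
\end{proof}

\section{Example and table}\label{sec:table}

Since $2/\sqrt N<1$, no two of the time-frequency shifts of
$u_1,\dots,u_{N-5}$ are proportional, and none is a chirp. Thus, for every
$N\ge6$, there are at least $(N-5)N^2$ CAZAC sequences with $u[0]=1$ other
than the chirps. Each is the first row of a circulant complex Hadamard
matrix. For the earlier constructions at prime lengths, see
\cite[Appendix~A]{Ben}.

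The case $N=6$ can be compared with a known classification. There are exactly
$48$ CAZAC sequences of length $6$ with $u[0]=1$ \cite{BF}, and $12$ of them
are chirps. The $36$ normalized shifts of $u_1$ must be all the others. In
particular, one of them is Bj\"orck's sequence
\[
(1,\ i\eta,\ -\eta,\ -i,\ -\bar\eta,\ i\bar\eta),\qquad
\eta^2-(1-\sqrt3)\eta+1=0 .
\]
Its square root of $3$ agrees with our field $K=\QQ(\sqrt{6\cdot2})$.

Table~\ref{tab} places Theorem~\ref{thm:main} among the earlier
constructions. The last two columns give upper bounds for the auto- and
cross-ambiguity functions away from the main peaks.

\begin{table}[ht]
\small
\begin{tabular}{|l|c|c|c|c|}
\hline
Construction & Length $N$ & CAZAC & Auto & Cross\\
\hline
Alltop \cite{All} & primes $\ge5$ & no & $1/\sqrt N$ & ---\\
\hline
Two-valued \cite{Gol} & $2^r-1$ & yes & $(1+o(1))/\sqrt N$ & ---\\
\hline
Weil representation \cite{GHS,WG} & primes & not in general
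 & $O(1/\sqrt N)$ & $O(1/\sqrt N)$\\
\hline
Bj\"orck \cite{Bj,BBW} & odd primes & yes & $2/\sqrt N+4/N$ & ---\\
\hline
Theorem~\ref{thm:main} & all $N\ge6$ & yes & $2/\sqrt N$ & $2/\sqrt N$\\
\hline
\end{tabular}
\medskip
\caption{Sequences with ambiguity functions of optimal order}
\label{tab}
\end{table}

\begin{thebibliography}{99}

\bibitem{All} W. O. Alltop, \emph{Complex sequences with low periodic
correlations}, IEEE Trans. Inform. Theory \textbf{26} (1980), 350--354.

\bibitem{AFK} M. Appleby, S. T. Flammia, and G. S. Kopp, \emph{A constructive
approach to Zauner's conjecture via the Stark conjectures}, arXiv:2501.03970.

\bibitem{BBW} J. J. Benedetto, R. L. Benedetto, and J. T. Woodworth,
\emph{Optimal ambiguity functions and Weil's exponential sum bound},
arXiv:1107.1887.

\bibitem{Ben} Y. Benoist, \emph{Fourier transform in cyclic groups},
arXiv:2406.11529.

\bibitem{Bj} G. Bj\"orck, \emph{Functions of modulus $1$ on $\ZZ_n$ whose
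Fourier transforms have constant modulus, and ``cyclic $n$-roots''}, Recent
Advances in Fourier Analysis and its Applications, Kluwer, 1990, 131--140.

\bibitem{BF} G. Bj\"orck and R. Fr\"oberg, \emph{A faster way to count the
solutions of inhomogeneous systems of algebraic equations, with applications
to cyclic $n$-roots}, J. Symbolic Comput. \textbf{12} (1991), 329--336.

\bibitem{Del} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES
\textbf{52} (1980), 137--252.

\bibitem{DMOS} P. Deligne, J. S. Milne, A. Ogus, and K.-y. Shih, \emph{Hodge
Cycles, Motives, and Shimura Varieties}, Lecture Notes in Math. 900,
Springer, 1982.

\bibitem{FV} L. D. Faddeev and A. Yu. Volkov, \emph{Abelian current algebra
and the Virasoro algebra on the lattice}, Phys. Lett. B \textbf{315} (1993),
311--318.

\bibitem{GRW} S. Garoufalidis, D. Radchenko, and C. Wheeler, \emph{Real
quadratic fields and finite quantum dilogarithms II: traces of quantum
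modular cocycles}, arXiv:2611.12257.

\bibitem{Gol} S. W. Golomb, \emph{Two-valued sequences with perfect periodic
autocorrelation}, IEEE Trans. Aerosp. Electron. Syst. \textbf{28} (1992),
383--386.

\bibitem{GHS} S. Gurevich, R. Hadani, and N. Sochen, \emph{The finite harmonic
oscillator and its applications to sequences, communication, and radar}, IEEE
Trans. Inform. Theory \textbf{54} (2008), 4239--4253.

\bibitem{Haa} U. Haagerup, \emph{Cyclic $p$-roots of prime length $p$ and
related complex Hadamard matrices}, arXiv:0803.2629.

\bibitem{Kop} G. S. Kopp, \emph{The Shintani--Faddeev modular cocycle: Stark
units from $q$-Pochhammer ratios}, arXiv:2411.06763.

\bibitem{KK} N. Kurokawa and S. Koyama, \emph{Multiple sine functions}, Forum
Math. \textbf{15} (2003), 839--876.

\bibitem{Lau} G. Laumon, \emph{Transformation de Fourier, constantes
d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES
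\textbf{65} (1987), 131--210.

\bibitem{LL} H. Liu and Z. Liu, \emph{An explicit upper bound of generalized
quadratic Gauss sums and its applications for asymptotically optimal
aperiodic polyphase sequence design}, arXiv:2601.16599.

\bibitem{RW1} D. Radchenko and C. Wheeler, \emph{Real quadratic fields and
finite quantum dilogarithms I}, arXiv:2609.21892.

\bibitem{RW2} D. Radchenko and C. Wheeler, preprint on the Stark reciprocity
laws for real quadratic fields, 2026; reference 14 in the bibliography of
\cite{Var}.

\bibitem{Rue} D. Ruelle, \emph{Zeta-functions for expanding maps and Anosov
flows}, Invent. Math. \textbf{34} (1976), 231--242.

\bibitem{Sab} C. Sabbah, \emph{Syst\`emes holonomes d'\'equations aux
$q$-diff\'erences}, $D$-Modules and Microlocal Geometry, de Gruyter, 1993,
125--147.

\bibitem{VLO} I. Van Loo and F. Oggier, \emph{Real fiducial vectors only exist
in dimensions $d\equiv3\pmod4$}, arXiv:2610.13168.

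\bibitem{Var} B. Varadarajan, \emph{Exact Weyl--Heisenberg SICs from
ghost-guided algebraic reconstruction}, arXiv:2612.04533.

\bibitem{WG} Z. Wang and G. Gong, \emph{New sequences design from Weil
representation with low two-dimensional correlation in both time and phase
shifts}, arXiv:0812.4487.

\end{thebibliography}

\end{document}
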